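\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathrm{i}}

\begin{document}

\title{\sc P\'olya's inequality for arbitrary open sets beyond the Berezin--Li--Yau constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study upper bounds for the eigenvalue counting function of the Dirichlet Laplacian on an arbitrary open set of finite measure in $\R^d$. P\'olya's conjecture asserts that this function never exceeds the leading term of Weyl's law. The Berezin--Li--Yau inequality gives such a bound up to the factor $(1+2/d)^{d/2}$. We lower this factor in every dimension $d\geq2$, with no assumption on the set or on the energy. In particular, we prove that in three dimensions P\'olya's inequality holds up to the factor $3/2$, in place of $2.15\ldots$ The proof combines Bessel's inequality for the eigenfunctions together with their first derivatives and a sum rule that controls the overlap between the two families.
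\end{abstract}

\section{Introduction}

The comparison of the eigenvalues of a fixed membrane with their semiclassical approximation goes back to Weyl. Let $\Omega\subset\R^d$ be an open set of finite measure $|\Omega|$, and let $N_\Omega(\lambda)$ be the number of eigenvalues of the Dirichlet Laplacian on $\Omega$ that do not exceed $\lambda$. As $\lambda\to\infty$, this number is asymptotic to
\[
W_\Omega(\lambda):=\frac{\omega_d|\Omega|}{(2\pi)^d}\,\lambda^{d/2},
\]
where $\omega_d$ is the volume of the unit ball. P\'olya \cite{Polya54} conjectured, originally in the plane, that $N_\Omega(\lambda)\leq W_\Omega(\lambda)$ for all $\lambda>0$, and he proved this for tiling domains \cite{Polya61}. The conjecture is also known for Cartesian products in which one factor, of dimension at least two, satisfies it \cite{Laptev}, and for balls \cite{FLPS}. Very recently, Tang and Wang \cite{TangWang} announced a proof for bounded simply connected planar domains, based on a unitary transport along the boundary curve. For general sets the conjecture is open.

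Without information about the geometry, the standard substitute is the estimate
\begin{equation}\label{BLY}
N_\Omega(\lambda)\leq\Bigl(1+\frac2d\Bigr)^{d/2}W_\Omega(\lambda),
\end{equation}
which follows from the work of Berezin \cite{Berezin} and of Li and Yau \cite{LiYau}, see also \cite{Laptev}. The factor in \eqref{BLY} equals $2$ in the plane and increases to $e$ with the dimension. The underlying inequality for sums of eigenvalues has been refined many times, see \cite{Melas,KVW,GLW,FLP}. The corrections obtained there depend on the shape or the size of $\Omega$, and they are not bounded below by a fixed multiple of the main term. Likewise, the bound of \cite{Urakawa} depends on a packing density of $\Omega$, and that of \cite{JiangLin} applies above an energy determined by $\Omega$. None of these results, therefore, lowers the constant in \eqref{BLY} for all sets and all energies. In the presence of a homogeneous magnetic field this is in fact impossible in the plane, where the factor $2$ is optimal \cite{FLW}. The work closest in its scope to ours is the recent preprint of Speciel \cite{Speciel}, in which a trace identity yields an asymptotically sharp eigenvalue bound for arbitrary bounded open sets in the plane. For $d\geq3$ we are not aware of a published constant, valid for all sets and energies, that is smaller than the one in \eqref{BLY}.

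The purpose of this paper is to show that the Berezin--Li--Yau constant can be lowered substantially in every dimension $d\geq2$. We obtain the factors $1.44$, $1.5$ and $1.56$ in dimensions two, three and four, and the factor $1.84$ in all higher dimensions. Our principal interest is in $d\geq3$, and the planar case is included because the argument is the same. We do not prove the conjecture itself, and Remark \ref{limitation} explains why the inequalities used here cannot do so on their own.

The starting point is the argument of Li and Yau. They apply Bessel's inequality to a plane wave restricted to $\Omega$ and the first $k$ eigenfunctions, and so bound the momentum density of these eigenfunctions by $|\Omega|$. Since the eigenfunctions vanish on the boundary, their first derivatives also belong to $L^2(\Omega)$, and the inner products of these derivatives with a plane wave are known exactly. If the derivatives were orthogonal to the eigenfunctions, including them in Bessel's inequality would improve the bound at momentum $\xi$ to $|\Omega|/(1+|\xi|^2/\lambda)$. They are not orthogonal in general. However, by the Thomas--Reiche--Kuhn sum rule, their total overlap with the eigenfunctions is at most $(d/2)\sum_{i\leq k}(\lambda-\lambda_i)$. We take this use of the sum rule from the proofs of Yang's inequality \cite{Yang,HarrellStubbe}. The overlap is thus small when most of the eigenvalues lie close to $\lambda$, which is the only situation in which \eqref{BLY} can be close to an equality. Our main estimate makes this alternative quantitative.

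Section \ref{notation} introduces the notation, Section \ref{results} contains the statements, and Section \ref{proofs} contains their proofs. Two elementary lemmas and the evaluation of the constants are placed in the Appendix.

\section{Notation and setup}\label{notation}

Throughout, $d\geq2$ and $\Omega\subset\R^d$ is a non-empty open set of finite measure. It need not be bounded or connected, and no regularity of its boundary is assumed. Functions are complex-valued. The inner product $(\cdot,\cdot)$ of $L^2(\Omega)$ is linear in its first argument, $\|\cdot\|$ is the corresponding norm, and $a_+:=\max\{a,0\}$.

\subsection{The Dirichlet Laplacian}

The Dirichlet Laplacian is the self-adjoint operator in $L^2(\Omega)$ defined by the form $\|\nabla u\|^2$ on $H^1_0(\Omega)$. Since $|\Omega|<\infty$, its resolvent is compact. Its eigenvalues $0<\lambda_1\leq\lambda_2\leq\dots$ are repeated according to multiplicity. We denote by
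\[
C_d:=\sup_{\Omega}\ \sup_{\lambda>0}\ \frac{N_\Omega(\lambda)}{W_\Omega(\lambda)}
\]
the best constant in P\'olya's inequality. Weyl's law gives $C_d\geq1$, and the conjecture states that $C_d=1$.

Functions on $\Omega$ are extended by zero to $\R^d$. We set
\[
p_j:=-\I\partial_j,\qquad e_\xi(x):=e^{\I\xi\cdot x}\quad(x\in\Omega),\qquad \widehat u(\xi):=(u,e_\xi),\qquad d\mu(\xi):=(2\pi)^{-d}d\xi .
\]
Then $\|e_\xi\|^2=|\Omega|$, and the map $u\mapsto\widehat u$ is an isometry from $L^2(\Omega)$ into $L^2(\R^d,\mu)$. The boundary condition enters through the identity
\begin{equation}\label{parts}
(p_ju,e_\xi)=\xi_j\,(u,e_\xi)\qquad\forall u\in H_0^1(\Omega),\ \xi\in\R^d,
\end{equation}
which holds on $C_{\rm c}^\infty(\Omega)$ by integration by parts and extends by density.

\subsection{Quantities associated with a trial space}

Let $E\subset H^1_0(\Omega)$ be a subspace of finite dimension $k$, with a basis $u_1,\dots,u_k$ that is orthonormal in $L^2(\Omega)$. Let $P$ be the orthogonal projection of $L^2(\Omega)$ onto $E$. We define the total energy and the total overlap of $E$ by
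\[
\T(E):=\sum_{i=1}^k\|\nabla u_i\|^2,\qquad\qquad \V(E):=\sum_{j=1}^d\sum_{i,l=1}^k\bigl|(p_ju_i,u_l)\bigr|^2 .
\]
Neither depends on the choice of basis. For $\xi\in\R^d$ we put
\[
w_\xi:=Pe_\xi,\qquad F(\xi):=\|w_\xi\|^2=\sum_{i=1}^k|\widehat u_i(\xi)|^2,\qquad m(\xi):=\bigl((p_jw_\xi,w_\xi)\bigr)_{j=1}^d .
\]
The vector $m(\xi)$ is real, because $p_j$ is symmetric on $H_0^1(\Omega)$. Finally, we set
\[
v(\xi):=\frac{\xi\cdot m(\xi)}{|\xi|\,F(\xi)}\qquad\text{if }\xi\neq0\text{ and }F(\xi)>0,
\]
and $v(\xi):=0$ otherwise. Thus $F$ is the momentum density of $E$, and $v(\xi)$ is the mean momentum of $w_\xi$ in the direction of $\xi$.

\subsection{Additional notation}

For $B>0$, $\sigma\in(0,2)$ and $y\geq0$, we write
\begin{equation}\label{Theta}
g_\sigma(y):=\frac{8(1+\sigma)y-1}{8+16\sigma^2y},\qquad\qquad
\Theta_{B,\sigma}(y):=\frac{\bigl(B-\sigma(2-\sigma)y\bigr)_+}{d/2+g_\sigma(y)} .
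\end{equation}
The last denominator is positive, since $g_\sigma\geq-1/8$. For a measurable function $\sigma:[0,\infty)\to(0,2)$ we define
\[
I_d(B,\sigma):=\int_0^\infty\Theta_{B,\sigma(y)}(y)^{d/2}\,dy .
\]

\section{Main results}\label{results}

\subsection{Bounds for the counting function}\label{counting}

The following theorem provides a family of upper bounds for $C_d$, each of which is a one-dimensional integral of an elementary function.

\begin{theorem}\label{general}
For every $B>d/2$ and every measurable function $\sigma:[0,\infty)\to(0,2)$, one has
\[
C_d\leq\frac{I_d(B,\sigma)}{B-d/2}.
\]
\end{theorem}

A suitable choice of $B$ and $\sigma$ gives our main result.

\begin{theorem}\label{main}
For every open set $\Omega\subset\R^d$ of finite measure and every $\lambda>0$, one has
\[
N_\Omega(\lambda)\leq K_d\,W_\Omega(\lambda),\qquad\qquad
K_d:=\begin{cases}1.44,&d=2,\\ 1.5,&d=3,\\ 1.56,&d=4,\\ 1.84,&d\geq5.\end{cases}
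\]
Equivalently,
\[
\lambda_k\geq K_d^{-2/d}\,4\pi^2\Bigl(\frac{k}{\omega_d|\Omega|}\Bigr)^{2/d}\qquad\forall k\in\N .
\]
\end{theorem}

\begin{remark}
The factor in \eqref{BLY} equals $2$, $2.15\ldots$ and $2.25$ for $d=2,3,4$, and it lies between $2.31$ and $e$ for $d\geq5$. In three dimensions, Theorem \ref{main} shows that every eigenvalue is at least $0.76$ times the value conjectured by P\'olya, whereas \eqref{BLY} gives $0.6$.
\end{remark}

The same constants apply to the vibrations of a clamped plate.

\begin{corollary}\label{plate}
Let $\Gamma_1\leq\Gamma_2\leq\dots$ be the eigenvalues of the operator in $L^2(\Omega)$ defined by the form $\|\Delta u\|^2$ on $H^2_0(\Omega)$. Then
\[
\#\{k:\Gamma_k\leq\Gamma\}\leq K_d\,\frac{\omega_d|\Omega|}{(2\pi)^d}\,\Gamma^{d/4}\qquad\forall\,\Gamma>0 .
\]
\end{corollary}

For comparison, the inequality of Levine and Protter \cite{LevineProtter} gives this bound with the larger factor $(1+4/d)^{d/4}$.

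\subsection{Inequalities for trial spaces}\label{trial}

Theorem \ref{general} rests on three propositions. The first two apply to any finite-dimensional subspace $E\subset H_0^1(\Omega)$ such that
\begin{equation}\label{low}
\|\nabla u\|^2\leq\|u\|^2\qquad\forall u\in E .
\end{equation}
We begin with a strengthening of the bound $F\leq|\Omega|$ used in \cite{LiYau}.

\begin{proposition}\label{bessel}
Suppose that $E$ satisfies \eqref{low}. Then for every $\xi\in\R^d$ one has $|v(\xi)|<1$ and
\begin{equation}\label{besseleq}
F(\xi)\left(1+\frac{\bigl(|\xi|-v(\xi)\bigr)^2}{1-v(\xi)^2}\right)\leq|\Omega| .
\end{equation}
\end{proposition}

\begin{remark}
The estimate \eqref{besseleq} has the form of Cantelli's bound for the mass that a probability distribution with given mean and variance can place at one point. Its proof uses the fact that a plane wave is a joint generalised eigenfunction of $p_1,\dots,p_d$. Magnetic momenta do not commute and have no such eigenfunctions, so there is no conflict with \cite{FLW}.
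\end{remark}

Integration over $\xi$ eliminates the unknown function $v$ in favour of the total overlap.

\begin{proposition}\label{integrated}
Suppose that $E$ has dimension $k$ and satisfies \eqref{low}. Then for every $B>0$ and every measurable function $\sigma:[0,\infty)\to(0,2)$, one has
\[
Bk-\frac d2\,\T(E)-\V(E)\leq I_d(B,\sigma)\,W_\Omega(1).
\]
\end{proposition}

For a spectral subspace, the overlap is controlled by the eigenvalues. The next statement is implicit in \cite{Yang,HarrellStubbe}, and we include a proof for completeness.

\begin{proposition}\label{sumrule}
Suppose that $\Omega$ is bounded, $\lambda_k\leq1$, and $E$ is spanned by the first $k$ Dirichlet eigenfunctions. Then
\[
\V(E)\leq\frac d2\sum_{i=1}^k(1-\lambda_i)=\frac d2\bigl(k-\T(E)\bigr).
\]
\end{proposition}

\begin{remark}\label{limitation}
Propositions \ref{bessel} and \ref{sumrule} alone cannot give $C_d=1$. Consider the formal data $v=0$, $\V=0$ and
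\[
F(\xi)=\frac{|\Omega|}{1+|\xi|^2}\quad\text{for }|\xi|<R,\qquad\qquad F(\xi)=0\quad\text{for }|\xi|\geq R .
\]
They satisfy \eqref{besseleq}, and they satisfy the inequality of Proposition \ref{sumrule} whenever $\int(|\xi|^2-1)F\,d\mu\leq0$. For $d=3$ this allows $R=4/3$, in which case
\[
\int F\,d\mu=3(R-\arctan R)\,W_\Omega(1)>1.21\,W_\Omega(1).
\]
We do not claim that such data arise from an open set.
\end{remark}

\section{Proofs}\label{proofs}

\subsection{Proofs for Section \ref{trial}}

We first record the moments of $F$ and $v$. Integrals with respect to $\mu$ are taken over $\R^d$.

\begin{lemma}\label{moments}
For every subspace $E\subset H_0^1(\Omega)$ of finite dimension $k$, one has
\[
\int F\,d\mu=k,\qquad \int|\xi|^2F\,d\mu=\T(E),\qquad \int|\xi|\,vF\,d\mu=\V(E),\qquad \int v^2F\,d\mu\leq\V(E),
\]
and all four integrals converge absolutely.
\end{lemma}

\begin{proof}
The first two identities are Plancherel's theorem. To obtain the other two relations, write
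\[
w_\xi=\sum_{i=1}^kc_i(\xi)u_i,\qquad c_i(\xi):=(e_\xi,u_i)=\overline{\widehat u_i(\xi)},
\]
and introduce the Hermitian matrices $M^j_{il}:=(p_ju_i,u_l)$. By Plancherel's theorem and \eqref{parts},
\begin{equation}\label{planch}
\int c_i\overline{c_l}\,d\mu=\delta_{il},\qquad\qquad\int\xi_j\,c_i\overline{c_l}\,d\mu=(p_ju_l,u_i)=\overline{M^j_{il}} .
\end{equation}
These integrals converge absolutely, since $c_i$ and $\xi_jc_i$ belong to $L^2(\R^d,\mu)$. As $m_j=\sum_{i,l}M^j_{il}c_i\overline{c_l}$, it follows that
\[
\int|\xi|\,vF\,d\mu=\int\xi\cdot m\,d\mu=\sum_{j,i,l}|M^j_{il}|^2=\V(E).
\]
Next, $m_j(\xi)=(Pp_jw_\xi,w_\xi)$, so the Cauchy--Schwarz inequality gives
\[
v(\xi)^2F(\xi)\leq\sum_{j=1}^d\|Pp_jw_\xi\|^2=\sum_{j=1}^d\sum_{l=1}^k\Bigl|\sum_{i=1}^kc_i(\xi)M^j_{il}\Bigr|^2 .
\]
By the first identity in \eqref{planch}, the integral of the right-hand side equals $\V(E)$.
\end{proof}

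\noindent{\bf A. Proof of Proposition \ref{bessel}}

\begin{proof}
If $\xi=0$ or $F(\xi)=0$, then $v(\xi)=0$ and the claim follows from $\|Pe_\xi\|^2\leq|\Omega|$. Otherwise, write $r=|\xi|$, $n=\xi/r$, $w=w_\xi$, $F=F(\xi)$, $v=v(\xi)$, and consider
\[
\varphi:=(n\cdot p)w-vw\in L^2(\Omega).
\]
By the definition of $v$, the function $\varphi$ is orthogonal to $w$. It does not vanish, because $\widehat\varphi(\eta)=(n\cdot\eta-v)\widehat w(\eta)$ and $w\neq0$. Since $w\in E$, the assumption \eqref{low} yields
\[
0<\|\varphi\|^2=\|(n\cdot p)w\|^2-v^2F\leq(1-v^2)F .
\]
In particular, $|v|<1$. Furthermore, $(w,e_\xi)=(w,Pe_\xi)=F$, and hence $(\varphi,e_\xi)=(r-v)F$ by \eqref{parts}. Bessel's inequality for the orthogonal pair $w,\varphi$ in $L^2(\Omega)$ now gives
\[
|\Omega|=\|e_\xi\|^2\geq\frac{|(w,e_\xi)|^2}{\|w\|^2}+\frac{|(\varphi,e_\xi)|^2}{\|\varphi\|^2}\geq F+\frac{(r-v)^2}{1-v^2}\,F . \qedhere
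\]
\end{proof}

\noindent{\bf B. Proof of Proposition \ref{integrated}}

\begin{proof}
Define
\[
J(\xi):=B-\frac d2|\xi|^2-\frac12\bigl(v(\xi)^2+|\xi|\,v(\xi)\bigr).
\]
By Lemma \ref{moments},
\begin{equation}\label{lower}
\int JF\,d\mu\geq Bk-\frac d2\,\T(E)-\V(E).
\end{equation}
We estimate the same integral from above by locating the superlevel sets of $JF$.

Let $y\geq0$, and suppose that $J(\xi)F(\xi)>y|\Omega|$. Then $F(\xi)>0$. Writing $r=|\xi|$ and $v=v(\xi)$, we infer from Proposition \ref{bessel} that
\[
J(\xi)>y\Bigl(1+\frac{(r-v)^2}{1-v^2}\Bigr).
\]
By the definition of $J$ and Lemma \ref{algebra}, applied with $\sigma=\sigma(y)$, this implies
\[
B>\frac d2r^2+\frac12(v^2+rv)+y\Bigl(1+\frac{(r-v)^2}{1-v^2}\Bigr)\geq\Bigl(\frac d2+g_\sigma(y)\Bigr)r^2+\sigma(2-\sigma)y .
\]
Thus $r^2<\Theta_{B,\sigma(y)}(y)$. In other words, the set $\{JF>y|\Omega|\}$ is contained in the ball of radius $\Theta_{B,\sigma(y)}(y)^{1/2}$ centred at the origin. Consequently,
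\[
\int JF\,d\mu\leq\int(JF)_+\,d\mu=|\Omega|\int_0^\infty\mu\bigl(\{JF>y|\Omega|\}\bigr)\,dy\leq\frac{\omega_d|\Omega|}{(2\pi)^d}\,I_d(B,\sigma).
\]
Together with \eqref{lower}, this proves the claim.
\end{proof}

\noindent{\bf C. Proof of Proposition \ref{sumrule}}

\begin{proof}
Let $(u_l)_{l\in\N}$ be an orthonormal basis of eigenfunctions whose first $k$ elements span $E$. Fix $j\in\{1,\dots,d\}$. Since $\Omega$ is bounded, one has $x_ju_i\in H_0^1(\Omega)$. Put
\[
a_{il}:=(x_ju_i,u_l),\qquad\qquad b_{il}:=(\partial_ju_i,u_l).
\]
The weak eigenvalue equations for $u_i$ and $u_l$, tested with $x_ju_l$ and $x_ju_i$ respectively, read
\[
\lambda_ia_{il}=(x_j\nabla u_i,\nabla u_l)+b_{il},\qquad\qquad\lambda_la_{il}=(x_j\nabla u_i,\nabla u_l)-b_{il}.
\]
Therefore
\begin{equation}\label{ab}
(\lambda_i-\lambda_l)a_{il}=2b_{il}.
\end{equation}
By Parseval's identity and integration by parts,
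\[
\operatorname{Re}\sum_{l=1}^\infty b_{il}\overline{a_{il}}=\operatorname{Re}\,(\partial_ju_i,x_ju_i)=-\frac12 .
\]
In view of \eqref{ab}, this is the sum rule
\[
\sum_{l=1}^\infty(\lambda_l-\lambda_i)|a_{il}|^2=1 .
\]
We multiply it by $1-\lambda_i\geq0$ and sum over $i\leq k$. The terms with $l>k$ are non-negative and may be dropped. Symmetrising the remaining terms by means of $|a_{il}|=|a_{li}|$, and using \eqref{ab} once more, we obtain
\[
\sum_{i=1}^k(1-\lambda_i)\geq\sum_{i,l=1}^k(1-\lambda_i)(\lambda_l-\lambda_i)|a_{il}|^2=\frac12\sum_{i,l=1}^k(\lambda_l-\lambda_i)^2|a_{il}|^2=2\sum_{i,l=1}^k|b_{il}|^2 .
\]
Summation over $j$ completes the proof.
\end{proof}

\subsection{Proofs for Section \ref{counting}}

\noindent{\bf A. Proof of Theorem \ref{general}}

\begin{proof}
Set $K:=I_d(B,\sigma)/(B-d/2)$, which we may assume to be finite. After a dilation of $\Omega$, it suffices to prove that $N_\Omega(1)\leq KW_\Omega(1)$. Let $k=N_\Omega(1)\geq1$.

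Suppose first that $\Omega$ is bounded, and let $E$ be the span of the first $k$ eigenfunctions. Then \eqref{low} holds, and Propositions \ref{sumrule} and \ref{integrated} give
\[
\Bigl(B-\frac d2\Bigr)k\leq Bk-\frac d2\,\T(E)-\V(E)\leq I_d(B,\sigma)\,W_\Omega(1).
\]
This proves the claim for bounded sets and, by dilation, for all values of $\lambda$.

For a general $\Omega$, fix $\varepsilon>0$. By density, there is a $k$-dimensional subspace of $C_{\rm c}^\infty(\Omega)$ on which $\|\nabla u\|^2\leq(1+\varepsilon)\|u\|^2$. Its elements are supported in a common bounded open set $\Omega'\subset\Omega$. The min-max principle and the bounded case yield
\[
k\leq N_{\Omega'}(1+\varepsilon)\leq KW_{\Omega'}(1+\varepsilon)\leq KW_\Omega(1+\varepsilon).
\]
It remains to let $\varepsilon\to0$.
\end{proof}

\noindent{\bf B. Proof of Theorem \ref{main} and Corollary \ref{plate}}

\begin{proof}
The bound for $N_\Omega$ follows from Theorem \ref{general} and Lemma \ref{constants}. The bound for $\lambda_k$ is equivalent to it, because $N_\Omega(\lambda)\geq k$ if and only if $\lambda_k\leq\lambda$.

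For $u\in H_0^2(\Omega)$ one has $\|\nabla u\|^2\leq\|u\|\,\|\Delta u\|$, so that $\Gamma_k\geq\lambda_k^2$ by the min-max principle. Hence $\#\{k:\Gamma_k\leq\Gamma\}\leq N_\Omega(\Gamma^{1/2})$, and the corollary follows.
\end{proof}

\appendix

\section{Appendix}

\subsection{Two elementary lemmas}

Minimising a quadratic polynomial, we find that for all $y\geq0$, $\sigma\in(0,2)$ and $r\in\R$,
\begin{equation}\label{quadratic}
\min_{v\in\R}\Bigl(y(r-\sigma v)^2+\frac12(v^2+rv)\Bigr)=\Bigl(y-\frac{(\sigma y-1/4)^2}{\sigma^2y+1/2}\Bigr)r^2=g_\sigma(y)\,r^2 .
\end{equation}

\begin{lemma}\label{algebra}
For all $y\geq0$, $\sigma\in(0,2)$, $r\in\R$ and $v\in(-1,1)$, one has
\[
\frac12(v^2+rv)+y\Bigl(1+\frac{(r-v)^2}{1-v^2}\Bigr)\geq g_\sigma(y)\,r^2+\sigma(2-\sigma)y .
\]
\end{lemma}

\begin{proof}
The claim follows from \eqref{quadratic} and the identity
\[
1+\frac{(r-v)^2}{1-v^2}=\sigma(2-\sigma)+(r-\sigma v)^2+\frac{\bigl(v(r-v)-(1-\sigma)(1-v^2)\bigr)^2}{1-v^2}. \qedhere
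\]
\end{proof}

\begin{lemma}\label{convex}
For fixed $B>0$ and $\sigma\in(0,2)$, the function $y\mapsto\Theta_{B,\sigma}(y)^{d/2}$ is convex on $[0,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{quadratic} with $r=1$,
\[
\Theta_{B,\sigma}(y)=\sup_{v\in\R}\left(\frac{B-\sigma(2-\sigma)y}{d/2+(v^2+v)/2+(1-\sigma v)^2y}\right)_{\!+}.
\]
Each fraction on the right has the form $(B-\alpha y)/(\beta+\gamma y)$ with $\alpha,\beta>0$ and $\gamma\geq0$. Its second derivative is $2\gamma(\alpha\beta+\gamma B)/(\beta+\gamma y)^3\geq0$. Taking positive parts, the supremum over $v$, and then the power $d/2\geq1$ preserves convexity.
\end{proof}

\subsection{Evaluation of the constants}

\begin{lemma}\label{constants}
For each $d\geq2$ there exist $B>d/2$ and a piecewise constant function $\sigma:[0,\infty)\to(0,2)$ such that $I_d(B,\sigma)<K_d\,(B-d/2)$.
\end{lemma}

\begin{proof}
Note that $g_1(y)=(16y-1)/(8+16y)$.

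\medskip\noindent{\bf Case $d=2$.} Take $B=9/4$ and $\sigma\equiv1$. The substitution $z=7+32y$ gives
\[
\frac{I_2(B,1)}{B-1}=\frac1{2560}\int_7^{79}\frac{(79-z)(z+9)}{z}\,dz=\frac{1944+711\log(79/7)}{2560}<1.433,
\]
where we used $\log(79/7)<2.424$.

\medskip\noindent{\bf Case $d=3$.} Take $B=11/4$, with $\sigma=1$ on $[0,1/4]$ and $\sigma=5/6$ on $(1/4,\infty)$. By \eqref{Theta},
\[
\Theta_{B,1}(y)=\frac{(11-4y)_+(2+4y)}{11+40y},\qquad\qquad
\Theta_{B,5/6}(y)=\frac{(99-35y)_+(18+25y)}{27(33+94y)} .
\]
The second function vanishes for $y\geq3$. The following values are rounded upwards.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
y&0&1/16&1/8&3/16&1/4\\\hline
\Theta_{B,1}^{3/2}&2.829&2.399&2.102&1.881&1.708
\end{array}
\]
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccc}
y&1/4&3/8&1/2&3/4&1&5/4&3/2\\\hline
\Theta_{B,5/6}^{3/2}&1.719&1.441&1.235&0.936&0.719&0.548&0.408
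\end{array}
\]
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccc}
y&7/4&2&9/4&5/2&11/4&3\\\hline
\Theta_{B,5/6}^{3/2}&0.290&0.190&0.109&0.046&0.006&0
\end{array}
\]
By Lemma \ref{convex}, the trapezoidal rule with these nodes gives an upper bound for the integral. The intervals $[0,1/4]$, $[1/4,1/2]$ and $[1/2,3]$ contribute less than $0.541$, $0.365$ and $0.968$, respectively. Hence
\[
I_3(B,\sigma)<1.874<\frac{15}{8}=\frac32\Bigl(B-\frac32\Bigr).
\]

\medskip\noindent{\bf Case $d=4$.} Take $B=51/16$ and $\sigma\equiv1$. The substitution $z=5+16y$ gives
\[
\frac{I_4(B,1)}{B-2}=\frac1{43776}\int_5^{56}\frac{(56-z)^2(z+3)^2}{z^2}\,dz=\frac{24877.8+17808\log(56/5)}{43776}<1.552,
\]
where we used $\log(56/5)<2.416$.

\medskip\noindent{\bf Case $d\geq5$.} Write $n=d/2$, and take $B=n+1$ and $\sigma\equiv1$. We use the inequality $(1+t/n)_+^n\leq e^t$ and the fact that $(1+g/n)^n\geq(1+g/2)^2$ for $n\geq2$ and $g>-2$. They give
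\[
\Theta_{B,1}(y)^n=\frac{\bigl(1+(1-y)/n\bigr)_+^n}{\bigl(1+g_1(y)/n\bigr)^n}\leq\frac{e^{1-y}}{\bigl(1+g_1(y)/2\bigr)^2}=e^{1-y}\Bigl(\frac23+\frac2{5+16y}\Bigr)^2 .
\]
Let $L:=\int_0^\infty e^{-y}(5+16y)^{-1}dy$. Integration by parts shows that
\[
\int_0^\infty\frac{e^{-y}}{(5+16y)^{2}}\,dy=\frac1{80}-\frac L{16},
\]
and therefore
\[
I_d(B,1)\leq e\Bigl(\frac{89}{180}+\frac{29}{12}L\Bigr).
\]
With $a=5/16$, one has $16L=e^aE_1(a)$, where $E_1$ is the exponential integral. Its alternating series, in which $\gamma_{\rm E}$ denotes Euler's constant, yields
\[
E_1(a)\leq-\gamma_{\rm E}-\log a+a-\frac{a^2}4+\frac{a^3}{18}<0.876 .
\]
Since $e^a<1.367$, we obtain $L<3/40$. It follows that $I_d(B,1)<e\,(89/180+29/160)<1.84$, as required.
\end{proof}

\end{document}
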